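\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\nn}[1]{[\![#1]\!]}

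\title[Global Weak Solutions to the Vlasov--Benney Equation]
{Global Weak Solutions to the Vlasov--Benney Equation with and without Collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Vlasov--Benney equation and the kinetic isothermal Euler equation, with or without Fokker--Planck collisions, have infinitely many global weak solutions for large data in every dimension $d\ge 2$. The data need only have finite entropy, continuous moments up to order two, and positive density. The solutions obey the energy balance and, unless the datum is a local Maxwellian of uniform temperature, the entropy inequality.
\end{abstract}

\maketitle

\section{Introduction}

In most plasmas the Debye length is far smaller than the scale of observation, and the charges of ions and electrons balance almost exactly. If the electrons are in thermal equilibrium, this balance determines the electric potential as a local function of the ion density. The distribution $f=f(t,x,v)$ of the ions at time $t$, position $x$, and velocity $v$ is then governed by
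\begin{equation}\label{1}
\partial_t f+v\cdot\nabla_x f-\nabla_x U(\rho_f)\cdot\nabla_v f=\nu\,\divv_v(\nabla_v f+vf)\ ,\qquad \rho_f:=\int_{\R^d}f\rd v\ ,
\end{equation}
in $Q:=(0,\infty)\times\T\times\R^d$, with the initial condition
\begin{equation}\label{2}
f(0,x,v)=f^0(x,v)\ ,\qquad (x,v)\in\T\times\R^d\ .
\end{equation}
Here $\T=\R^d/(2\pi\Z)^d$ carries the normalized Lebesgue measure and $\nu\ge 0$ is the collision frequency. The Boltzmann law for the electrons gives $U(\rho)=\ln\rho$, and \eqref{1} with $\nu=0$ is then called the \emph{kinetic isothermal Euler equation}. The linearized law gives $U(\rho)=\rho$ and the \emph{Vlasov--Benney} (or Vlasov--Dirac--Benney) \emph{equation}, which is also related to long water waves and to the semiclassical limit of the cubic Schr\"odinger equation. More on these models can be found in \cite{Bardos,GPI,HK}.

The force in \eqref{1} is one derivative less regular than the density, and this has shaped the existing theory. For the Vlasov--Benney equation, local solutions are known for analytic data \cite{JN}, for one-bump profiles in dimension one \cite{BB}, and for Sobolev data satisfying a Penrose stability condition \cite{HKR}. Without such a condition the problem is ill-posed in Sobolev spaces \cite{Baradat,BN,HKN}. Global analytic solutions near equilibrium were obtained in \cite{Braukhoff} for a variant with a strong relaxation term. Global weak solutions for large data are classical for the Coulomb force \cite{Arsenev}, which gains one derivative on the density. They were constructed in \cite{CJ} for the repulsive Manev force, which neither gains nor loses one. To our knowledge, no such result is available for \eqref{1}, whether $\nu=0$ or $\nu>0$. For general smooth unstable data even local weak solutions seem to be unknown.

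In this article we construct global weak solutions to \eqref{1}-\eqref{2} for $d\ge2$ without any smallness, stability, or differentiability assumption on $f^0$. They are continuous and positive for $t>0$, and they satisfy the energy balance and the entropy inequality (the latter with an arbitrarily small loss for one explicit family of data). There are infinitely many of them for each datum, even in the presence of collisions.

Let us describe the obstacles and the way we get around them. The natural a priori bounds give no control of $\nabla_x\rho_f$, so they do not allow one to pass to the limit in the force term. We use convex integration instead. We first solve a relaxed problem, in which \eqref{1} is only required to hold up to a residual that preserves mass, momentum, and energy locally. The main difficulty at this stage is that smoothing out a density oscillation may cost more kinetic energy than it releases; this happens for $U(\rho)=\rho$ and $d\ge3$. We therefore run a Galerkin scheme, filter it with a Fej\'er kernel, and restart it whenever the unresolved energy reaches a fixed fraction of the energy held in reserve.

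We then remove the residual by means of freely streaming waves of the form $A(v)\sin(\lambda k\cdot(x-(t-t_j)v))$. If $A$ integrates to zero on every hyperplane orthogonal to $k$, such a wave has no density. Yet a short density pulse at time $t_j$ interacts with it and produces a mean flux in velocity proportional to $kA$, and these fluxes generate all admissible residuals. The wave can be switched on shortly before $t_j$ and off shortly afterwards, so that collisions have no time to act on it. Two further points require care: the conservation laws have to be restored exactly after each step, and $f$ has to stay positive at large velocities. The second point is handled by a polynomial tail which follows the potential adiabatically.

Several ingredients have antecedents. The passage from subsolutions to solutions goes back, in fluid mechanics, to \cite{DLS09,DLS13}; it was used as an existence method in \cite{Wiedemann} and for transport equations in \cite{MS}. Concentration in time together with a temporal corrector is taken from \cite{CL21,CL22}. The decay of free waves by phase mixing is the mechanism behind Landau damping and plasma echoes \cite{MV}, and fluxes along $k$ with zero integral on the hyperplanes $k\cdot v=\mathrm{const}$ are those of the Lenard--Balescu operator \cite{Lenard}. Global subsolutions of the isentropic Euler equations with adiabatic exponent at most $1+2/d$ were obtained by mollification in \cite{BM,CVY}, and the conversion of an energy defect into heat at a restart appears in \cite{FJL}. In kinetic theory, convex integration was recently applied to the stationary isotropic Landau equation \cite{GGN} and to the fluid component of the Vlasov--Navier--Stokes system \cite{Li}. Non-uniqueness for a forced Vlasov--Poisson equation is shown in \cite{Iacobelli}.

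\section{Existence}

We put $\jv:=(1+|v|^2)^{1/2}$ and denote the moments of a function $g$ by
$$
(\rho_g,m_g,P_g,q_g):=\int_{\R^d}\Big(1,\ v,\ v\otimes v,\ \frac{|v|^2}{2}v\Big)\,g\rd v\ .
$$
Let $\Phi$ and $p$ be primitives of $U$ and of $s\mapsto sU'(s)$, respectively. Our assumptions are as follows:

\begin{itemize}
\item[$(h_1)$] We have $d\ge2$ and $\nu\ge0$. The function $U$ is real analytic on $(0,\infty)$ with $U'>0$, and $0\le p''\le\Gamma U'$ for some $\Gamma>0$.
\item[$(h_2)$] The function $f^0$ is non-negative, has unit mass, and $(|v|^2+|\ln f^0|)f^0\in L_1(\T\times\R^d)$.
\item[$(h_3)$] The moments $(\rho^0,m^0,P^0):=(\rho_{f^0},m_{f^0},P_{f^0})$ are continuous on $\T$, and $\rho^0>0$.
\end{itemize}

\noindent Hypothesis $(h_1)$ holds for $U'(s)=s^{\gamma-2}$ with any $\gamma\ge1$, and so for both models of the introduction. The normalization of the mass is no restriction, since $(h_1)$ is invariant under dilations of the argument of $U$.

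With integrals taken over $\T\times\R^d$, the kinetic energy, the entropy, and the Fisher information are
$$
\cK(g):=\iint\frac{|v|^2}{2}g\ ,\qquad \cH(g):=\iint g\ln g\ ,\qquad \cI(g):=\iint\frac{|\nabla_vg|^2}{g}\ .
$$
The total energy is $\cE(g):=\cK(g)+\Psi(\rho_g)$, where $\Psi(\rho):=\int_{\T}\Phi(\rho)\rd x$. We call
$$
\cM[\rho,u,\theta]:=\rho(x)\,(2\pi\theta)^{-d/2}\,e^{-|v-u(x)|^2/2\theta}\ ,
$$
with $\theta>0$ independent of $x$, an \emph{isothermal Maxwellian}.

\begin{deff}\label{D}
A \emph{global weak solution} to \eqref{1}-\eqref{2} is a non-negative function
$$
f\in\mathcal C\big([0,\infty);L_1(\T\times\R^d;\jv^2\rd x\rd v)\big)\cap\mathcal C(Q)
$$
with $f(0)=f^0$ such that $\rho_f$ is continuous and positive on $[0,\infty)\times\T$, $\nabla_x\rho_f\in L_{1,loc}((0,\infty);\mathcal C(\T))$, and
\begin{equation}\label{weak}
\int_Q f\,\big(\partial_t\varphi+v\cdot\nabla_x\varphi-\nabla_xU(\rho_f)\cdot\nabla_v\varphi+\nu\Delta_v\varphi-\nu v\cdot\nabla_v\varphi\big)\rd v\rd x\rd t=0
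\end{equation}
for all $\varphi\in\mathcal C_c^\infty(Q)$.
\end{deff}

The force term in \eqref{weak} is thus an ordinary product of functions, and no defect measure is involved. We can now state the main result.

\begin{thm}\label{T}
Suppose $(h_1)-(h_3)$. Put $H^*:=\cH(f^0)$ if $f^0$ is not an isothermal Maxwellian, and let $H^*>\cH(f^0)$ be arbitrary otherwise. Then \eqref{1}-\eqref{2} has infinitely many global weak solutions which are positive in $Q$ and satisfy, for all $t\ge0$,
\begin{align}
\cE(f(t))+\nu\int_0^t\big(2\cK(f)-d\big)\rd s&=\cE(f^0)\ ,\label{en}\\
\cH(f(t))+\nu\int_0^t\big(\cI(f)-d\big)\rd s&\le H^*\ .\label{ent}
\end{align}
\end{thm}

The sum of \eqref{en} and \eqref{ent} is the free energy inequality
$$
(\cE+\cH)(f(t))+\nu\int_0^t\iint\frac{|\nabla_vf+vf|^2}{f}\rd s\le\cE(f^0)+H^*\ .
$$
Theorem~\ref{T} covers analytic data and Penrose stable data. Hence this inequality does not yield weak-strong uniqueness in the class of Definition~\ref{D}.

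\section{A Relaxed Problem}\label{S3}

We assume $(h_1)-(h_3)$ from now on. By $\chi$ we denote a smooth radial cut-off function, on $\R$ or $\R^d$, with values in $[0,1]$, equal to one on the unit ball and supported in the ball of radius two. We shall often use that a finite, linearly independent family of polynomials has a dual family of smooth functions supported in the unit ball.

Let $\cS^n$ be the space of smooth functions $g$ on $Q$ such that $|\partial_{t,x}^\alpha\partial_v^\beta g|\le C_{\alpha,\beta}\jv^{-n-|\beta|}$ for all $\alpha,\beta$, locally uniformly in $t>0$, and let $\cS^\infty:=\bigcap_n\cS^n$. We set
$$
\cT g:=\partial_tg+v\cdot\nabla_xg-\nu\divv_v(\nabla_vg+vg)\ ,\qquad \cN(f):=\cT f-\nabla_xU(\rho_f)\cdot\nabla_vf\ .
$$
A function $Z$ is \emph{conservative} if $\int(1,v,|v|^2)Z\rd v=0$ for all $(t,x)$. Next, let
$$
M:=d+4\ ,\qquad h(t,v):=e^{-4\nu t}\jv^{-M}\ ,
$$
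and let $h^\flat=h^\flat(t,v)$ be obtained from $-M\jv^{-2}h$ by a smooth modification in the unit ball which makes all its moments of order at most three vanish. Direct computation gives
\begin{equation}\label{h}
h^\flat,\ \cT h,\ \cT h^\flat\in\cS^{M+2}\ ,\qquad \nabla_vh=vh^\flat\quad\text{for }|v|\ge1\ .
\end{equation}

\begin{deff}
A \emph{subsolution} is a function $f\in h+\cS^{M+2}$ of unit mass such that $\rho_f>0$ and $\cN(f)$ is a conservative element of $\cS^{M+2}$.
\end{deff}

If $(\rho,m,P,q)$ are the moments of $f$, then $\cN(f)$ is conservative if and only if
\begin{align}
\partial_t\rho+\divv_x m&=0\ ,\label{c0}\\
(\partial_t+\nu)m+\divv_x P+\nabla_x p(\rho)&=0\ ,\label{c1}\\
\tfrac12(\partial_t+2\nu)\tr P+\divv_x q+m\cdot\nabla_x U(\rho)-\nu d\rho&=0\ .\label{c2}
\end{align}
Indeed, the left-hand sides are the integrals of $\cN(f)$ against $1$, $v$, and $|v|^2/2$. In particular, every subsolution satisfies
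\begin{equation}\label{dE}
\frac{\mathrm d}{\mathrm dt}\cE(f)=\nu\big(d-2\cK(f)\big)\ .
\end{equation}
We measure the margin in \eqref{ent} by
$$
\Theta_g(t):=H^*-\cH(g(t))-\nu\int_0^t\big(\cI(g)-d\big)\rd s\ ,\qquad \Theta^*_g(t):=\inf_{\tau\ge t}\Theta_g(\tau)\ .
$$
This section is devoted to the following result.

\begin{prop}\label{P3}
There are infinitely many positive subsolutions $\bar f$ with $\rho_{\bar f}\not\equiv1$ which satisfy \eqref{en} and $\Theta^*_{\bar f}(t)>0$ for $t>0$, and for which, as $t\to0$, $\bar f(t)\to f^0$ in $L_1(\jv^2\rd x\rd v)$ and $\rho_{\bar f}(t)\to\rho^0$ uniformly.
\end{prop}

We first construct the bulk of $\bar f$. A \emph{path} on $(0,\tau]$ is a pair $(g,\Pi)$ with the following properties. The function $g\ge0$ is of class $\cS^\infty$ on $(0,\tau]$ and has unit mass, and $\cI(g)$ is integrable on $(0,\tau)$. The density $\rho:=\rho_g$ is positive and tends to $\rho^0$ uniformly as $t\to0$. Finally, $\Pi=\Pi(t,x)$ is a smooth symmetric matrix field and, with $m:=m_g$,
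\begin{equation}\label{lin}
\partial_t\rho+\divv_x m=0\ ,\qquad (\partial_t+\nu)m+\divv_x\Pi=0\ .
\end{equation}
Given a path, the kinetic energy $K$ demanded by \eqref{en} is the solution of
\begin{equation}\label{K}
K(t)+\Psi(\rho(t))+\nu\int_0^t(2K-d)\rd s=\cE(f^0)\ .
\end{equation}
We define the \emph{reserve} $r:=K-\cK(g)$ and the stresses
\begin{equation}\label{R}
R_0:=\Pi-p(\rho)\Id-P_g\ ,\qquad R:=R_0+\frac2d\Big(r-\frac12\int_{\T}\tr R_0\rd x\Big)\Id\ ,
\end{equation}
so that $\frac12\int\tr R\rd x=r$. The path is \emph{strict} if $R$ is positive definite and $\Theta_g>0$ on $(0,\tau]$. It is \emph{Maxwellian at} $\tau$ if, for $t$ near $\tau$, we have $g=\cM[\rho,m/\rho,\theta(t)]$ and $\rho$, $m$, $\Pi$ are trigonometric polynomials in $x$ of bounded degree.

\subsection{The Initial Layer}

\begin{lem}\label{L3.1}
There are $t_1>0$ and a strict path on $(0,t_1]$ which is Maxwellian at $t_1$ and satisfies $\rho\not\equiv1$ and $g(t)\to f^0$ in $L_1$ as $t\to0$.
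\end{lem}

\begin{proof}
Put $u^0:=m^0/\rho^0$ and choose $\theta_0>0$ such that $g^*:=\cM[\rho^0,u^0,\theta_0]$ has the same kinetic energy as $f^0$. Then $\cH(f^0)-\cH(g^*)=\iint f^0\ln(f^0/g^*)$, which is positive unless $f^0=g^*$. Hence $\cH(g^*)<H^*$ in all cases. We fix $\theta_1<\theta_0$ so close to $\theta_0$ that $g^0:=\cM[\rho^0,u^0,\theta_1]$ satisfies $\alpha':=H^*-\cH(g^0)>0$. Let $\alpha:=(\theta_0-\theta_1)/4$ and choose a symmetric matrix $S$ of trigonometric polynomials such that, in the operator norm,
\begin{equation}\label{S}
|S-(P_{g^0}-P^0)|\le\alpha\ ,\qquad\text{whence}\qquad \frac1d\int_{\T}\tr S\rd x\le-3\alpha\ .
\end{equation}

Take real Schwartz functions $\psi_i$ with compactly supported Fourier transforms which are dual to the monomials of degree at most two. By $(h_3)$ there are $c_i\in\mathcal C(\T)$ such that $F(x,w):=\sum_ic_i(x)\psi_i(w)$ has the moments $(\rho^0,m^0,P^0+p(\rho^0)\Id)$. With $s(t):=\int_0^te^{-\nu\tau}\rd\tau$, the triple
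$$
\int_{\R^d}\big(1,\ e^{-\nu t}w,\ e^{-2\nu t}w\otimes w\big)\,F(x-s(t)w,w)\rd w
$$
solves \eqref{lin} and converges uniformly to these moments as $t\to0$. For $t>0$ it is smooth and consists of trigonometric polynomials of degree $O(1/s(t))$.

Let $\sigma:(0,1]\to[0,1]$ be smooth and $\iota\in\{0,1\}$. We define $(\rho,m,\Pi)$ by adding to this triple the solution of \eqref{lin} with zero initial values and stress $\sigma S+\iota\, t\cos x_1\,\Id$. In the rest of the proof, $o(1)$ refers to $t\to0$ and is uniform in $x$, $\sigma$, and $\iota$. Thus
\begin{equation}\label{o1}
(\rho,m)=(\rho^0,m^0)+o(1)\ ,\qquad \Pi-p(\rho)\Id=P^0+\sigma S+o(1)\ ,
\end{equation}
and $K=\cK(f^0)+o(1)$ by \eqref{K}.

Next, let $f^\natural(t)$ be the convolution in $v$ of $\chi(v/\ell(t))\,e^{t\Delta_x}f^0$ with the centred Gaussian of covariance $\sqrt t\,\Id$. Here $\ell$ is smooth and so large that the truncation changes the moments of order at most two by less than $t$, uniformly in $x$, and $\ell(t)\ge 1/t$. Then $f^\natural(t)\to f^0$ in $L_1$, these moments converge uniformly, and $\cI(f^\natural(t))\le d/\sqrt t$. Moreover, $\cH(f^\natural(t))\le\cH(f^0)+o(1)$: the two convolutions do not increase $\cH$, and the truncation is controlled by the inequality $-y\ln y\le|v|^2y+e^{-|v|^2}$.

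Let $g^\natural$ be obtained from $f^\natural$ by a multiplication and a translation in $v$, both depending on $(t,x)$, so that its density and momentum are $\rho$ and $m$. The factor is $1+o(1)$ and the translation is $o(1)$. Hence $g^\natural$ has the properties just listed, with $\cI(g^\natural)\le 2d/\sqrt t$ for small $t$. We put
$$
g:=(1-\sigma)\,g^\natural+\sigma\,\cM[\rho,m/\rho,\theta_1]\ .
$$
By \eqref{o1}, $R_0=\sigma(S-P_{g^0}+P^0)+o(1)$, while the coefficient of $\Id$ in the definition of $R$ equals $-\frac\sigma d\int\tr S\rd x+o(1)$. Using \eqref{S} and the convexity of $\cH$ and $\cI$, we find a non-decreasing function $\delta$ with $\delta(0+)=0$, independent of $\sigma$ and $\iota$, such that
$$
R\ge(2\alpha\sigma-\delta)\Id\ ,\qquad \Theta_g\ge\alpha'\sigma-\delta
$$
for small $t$. We now take $t_1$ small and $\sigma>\delta/\min\{\alpha,\alpha'\}$ on $(0,t_1]$, with $\sigma(0+)=0$ and $\sigma=1$ near $t_1$. At least one of the two values of $\iota$ gives $\rho\not\equiv1$.
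\end{proof}

\subsection{Global Continuation}

Let $\kappa:=1/\max\{1,d\Gamma/2\}$.

\begin{lem}\label{L3.2}
Consider a strict path on $(0,\tau]$ which is Maxwellian at $\tau$, and let $0<\varepsilon<\Theta_g(\tau)$. For some $\tau'\in(\tau,\tau+1]$, it extends to a strict path on $(0,\tau']$ which is Maxwellian at $\tau'$ and satisfies $\Theta_g>\Theta_g(\tau)-\varepsilon$ on $[\tau,\tau']$. In addition,
\begin{equation}\label{alt}
\tau'=\tau+1\qquad\text{or}\qquad r(\tau')>\Big(1+\frac\kappa2\Big)e^{-4\nu(\tau'-\tau)}\,r(\tau)\ .
\end{equation}
\end{lem}

\begin{proof}
Let $X_n$ be the space of $\R^d$-valued trigonometric polynomials with frequencies in $[-n,n]^d$, and let $F_n\ge0$ be the Fej\'er kernel, with Fourier coefficients $\prod_i(1-|\xi_i|/(n+1))_+$. For large $n$ there are trigonometric polynomials $(\rho^n,m^n)$, with the same frequencies as $(\rho,m)(\tau)$, such that $F_n*(\rho^n,m^n)=(\rho,m)(\tau)$. They converge uniformly to $(\rho,m)(\tau)$. For $t\ge\tau$ we look for $\varrho(t,x)>0$, $u(t)\in X_n$, and $\theta(t)>0$ solving
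\begin{gather*}
\partial_t\varrho+\divv_x(\varrho u)=0\ ,\qquad \frac d2\,\theta'=-\theta\int_{\T}\varrho\divv_x u\rd x+\nu d(1-\theta)\ ,\\
\int_{\T}\big[(\partial_t+\nu)(\varrho u)+\divv_x(\varrho u\otimes u)+\nabla_x(\theta\varrho+p(\varrho))\big]\cdot\varphi\rd x=0\ ,\quad\varphi\in X_n\ .
\end{gather*}
At $t=\tau$ we keep the given temperature, set $\varrho=\rho^n$, and require $\varrho u-m^n$ to be orthogonal to $X_n$. Note that then $\int\varrho|u|^2\rd x\le\int|m^n|^2/\rho^n\rd x$.

Solving the first equation by characteristics, a contraction argument gives a smooth local solution. Testing with $\varphi=u$, we see that $G:=\cM[\varrho,u,\theta]$ satisfies
\begin{equation}\label{gal}
\frac{\mathrm d}{\mathrm dt}\cE(G)=\nu\big(d-2\cK(G)\big)\ ,\qquad \frac{\mathrm d}{\mathrm dt}\cH(G)=\nu\big(d-\cI(G)\big)\ ,
\end{equation}
where $\cH(G)=\int\varrho\ln\varrho\rd x-\frac d2\ln(2\pi e\theta)$ and $\cI(G)=d/\theta$. Since $\Psi(\varrho)\ge\Phi(1)$ and $\int\varrho\ln\varrho\rd x\ge0$, it follows that $\theta$, $1/\theta$, $\int\varrho|u|^2\rd x$, and $\int\varrho\ln\varrho\rd x$ are bounded on bounded time intervals. The last bound forces the measure of $\{\varrho\ge1/2\}$ to stay away from zero. A non-zero element of $X_n$ vanishes only on a null set, so the compactness of the unit sphere of $X_n$ shows that $u$ stays bounded in $X_n$. The solution is therefore global.

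For $t\ge\tau$ we put
$$
(\rho,m,\Pi):=F_n*\big(\varrho,\ \varrho u,\ \varrho u\otimes u+(\theta\varrho+p(\varrho))\Id\big)\ ,\qquad g:=\cM[\rho,m/\rho,\theta]\ .
$$
The frequencies of $F_n$ lie in $[-n,n]^d$, so \eqref{lin} holds exactly. The function $g$ is continuous at $\tau$, although $\Pi$ may jump there. By Jensen's inequality, $\cH(g)\le\cH(G)$,
$$
R_0=F_n*(\varrho u\otimes u)-\frac{m\otimes m}{\rho}+\big(F_n*p(\varrho)-p(\rho)\big)\Id\ge0\ ,
$$
and both $\delta_1:=\cK(G)-\cK(g)$ and $\delta_2:=\Psi(\varrho)-\Psi(\rho)$ are non-negative. As $\Gamma\Phi-p$ is convex, $\delta:=\delta_1+\delta_2$ satisfies
\begin{equation}\label{trR}
\frac12\int_{\T}\tr R_0\rd x\le\delta_1+\frac{d\Gamma}{2}\delta_2\le\frac\delta\kappa\ .
\end{equation}
Furthermore, $\delta(\tau)\to0$ and $\cH(G(\tau))\to\cH(g(\tau))$ as $n\to\infty$. Setting $\tilde r:=r-\delta$, we may thus fix $n$ such that
$$
\delta(\tau)<\kappa\tilde r(\tau)\ ,\qquad(1+\kappa)\tilde r(\tau)>(1+\kappa/2)\,r(\tau)\ ,
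$$
and, by \eqref{gal} and $\cI(g)=\cI(G)$, such that $\Theta_g>\Theta_g(\tau)-\varepsilon$ for $t\ge\tau$.

Let $\tau'$ be the first time in $(\tau,\tau+1]$ at which $\delta=\kappa\tilde r$, and $\tau':=\tau+1$ if there is none. Since $\tilde r=K+\Psi(\rho)-\cE(G)$, we infer from \eqref{K} and \eqref{gal} that
$$
\tilde r'=-2\nu(\tilde r+\delta_2)\ge-4\nu\tilde r\quad\text{on }[\tau,\tau']\ .
$$
Hence $r-\delta/\kappa\ge\kappa\tilde r>0$ on this interval, and $R>0$ by \eqref{trR}. If $\tau'<\tau+1$, then $r(\tau')=(1+\kappa)\tilde r(\tau')$, which gives \eqref{alt}.

It remains to smooth the junction. Extend the old pair $(\Pi,\theta)$ smoothly beyond $\tau$, with $\Pi$ of bounded degree. For small $\eta>0$, replace $(\Pi,\theta)$ on $[\tau,\tau']$ by the convex combination of the old and the new pair in which the old one has weight $\chi((t-\tau)/\eta)$, and recompute $(\rho,m)$ from \eqref{lin}. The resulting path is smooth and Maxwellian at $\tau'$, and $\rho$, $m$, $\theta$, $K$, $r$, $\Theta_g$ have changed by $O(\eta)$. The same is true of $R$ outside $[\tau,\tau+2\eta]$. On that interval $R$ is within $O(\eta)$ of a convex combination of $R(\tau-)$ and $R(\tau+)$, because \eqref{R} is affine in $\Pi$. All the strict inequalities thus persist for small $\eta$.
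\end{proof}

\subsection{Proof of Proposition~\ref{P3}}

Starting from Lemma~\ref{L3.1}, we apply Lemma~\ref{L3.2} repeatedly, with losses $\varepsilon$ adding up to $\Theta_g(t_1)/2$. If the endpoints stayed bounded, the second alternative in \eqref{alt} would hold from some step on, and $r$ would be unbounded on a bounded interval. This is impossible since $0<r\le K\le\cE(f^0)+\nu dt-\Phi(1)$. We thus obtain a strict path on $(0,\infty)$ with $\Theta_g^*>0$.

The field $P:=P_g+R$ satisfies \eqref{c1} and $\frac12\int\tr P\rd x=K$. By \eqref{K}, the sum of the terms of \eqref{c2} not involving $q$ has zero mean in $x$, so \eqref{c2} has a smooth solution $q$. We now let a few fast particles carry the missing moments. For large $L$ put
$$
f_1:=(1-\chi(v/L))^2\,\big(h+U(\rho)h^\flat\big)\ ,\qquad \beta:=L^{-2}+\rho_{f_1}\ ,
$$
$$
f_2:=\Big(1-\frac\beta\rho\Big)\,g\Big(t,x,v+\frac m\rho-\frac m{\rho-\beta}\Big)\ ,\qquad R':=P-P_{f_1}-P_{f_2}\ .
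$$
All statements about large $L$ are locally uniform in $t>0$. The function $f_1$ is non-negative and even in $v$, and $R'=R+O(L^{-2})$ is positive definite. Let $G_{R'}$ be the centred Gaussian of covariance $R'$. Let $\psi\in\mathcal C_c^\infty(\R^d,\R^d)$ have vanishing moments up to order two and satisfy $q_{y\cdot\psi}=y$ for $y\in\R^d$. Then
$$
f_3:=L^{-d-2}\big(G_{R'}+L^{-1}(q-q_{f_2})\cdot\psi\big)(v/L)
$$
is positive, and $\bar f:=f_1+f_2+f_3$ has exactly the moments $(\rho,m,P,q)$.

As $L\to\infty$, we have $\bar f\to g$ in $L_1$, $\cH(f_2)\to\cH(g)$, and $\cI(f_1)+\cI(f_3)\to0$. Also $\cI(f_2)\le\cI(g)$ and $f_1+f_3\le1/L$. The subadditivity of $\cI$ and the convexity inequality
$$
(y+z)\ln(y+z)\le y\ln\frac{y}{1-1/L}+z\ln(Lz)
$$
then give $\cI(\bar f)\le\cI(g)+o(1)$ and $\cH(\bar f)\le\cH(g)+o(1)$. We choose for $L$ a smooth function of $t$, so large that these two errors are at most $e^{-t}\Theta_g^*(t)/(2+2\nu)$ and that $\|\bar f(t)-g(t)\|_1\le t$. Since $\Theta_g^*$ is non-decreasing, $\Theta_{\bar f}\ge\Theta_g^*/2$.

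Now $\bar f-h-U(\rho)h^\flat\in\cS^\infty$. By \eqref{h} the terms $v\cdot\nabla_xU(\rho)\,h^\flat$ and $-\nabla_xU(\rho)\cdot\nabla_vh$ cancel for $|v|\ge1$, whence $\cN(\bar f)\in\cS^{M+2}$. Thus $\bar f$ is a subsolution, and \eqref{en} is \eqref{K}. As $t\to0$, we have $\bar f(t)\to f^0$ in $L_1$ and $\cK(\bar f(t))\to\cK(f^0)$, which gives convergence with the weight $\jv^2$. Finally, $\bar f(1)\ne g(1)$ because $R>0$, while $\bar f(1)\to g(1)$ as $L(1)\to\infty$. Varying $L$ therefore yields infinitely many subsolutions.\qed

\section{Removing the Residual}\label{S4}

We now show that a positive subsolution with non-constant density is uniformly close to exact solutions.

\begin{prop}\label{P4}
Let $\bar f$ be a positive subsolution with $\rho_{\bar f}\not\equiv1$, and let $\epsilon$ be a positive continuous function on $(0,\infty)$. There is a positive $f\in\mathcal C(Q)$ with $\nabla_x\rho_f\in L_{1,loc}((0,\infty);\mathcal C(\T))$ which satisfies \eqref{weak}, \eqref{dE}, and
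\begin{equation}\label{close}
|f-\bar f|\le\epsilon(t)\jv^{-M}\ ,\qquad\int_0^\infty\epsilon^{-2}\,\big\|\jv^M\nabla_v(f-\bar f)\big\|_\infty^2\rd t\le1\ .
\end{equation}
\end{prop}

Functions of $x$ will be measured in the Wiener algebra $\cA$, with norm $\|z\|_\cA:=\sum_{\xi\in\Z^d}|\hat z(\xi)|\ge\|z\|_\infty$. Bounded Fourier multipliers act boundedly on $\cA$, and multiplication by $e^{i\xi\cdot x}$ is an isometry. We put
$$
|Z|_n(t):=\sup_v\jv^n\|Z(t,\cdot,v)\|_\cA\ ,\qquad \nn{z}:=\int_0^\infty\big(\|z\|_\cA+\|\nabla_{t,x}z\|_\cA\big)\rd t\ .
$$
If $z$ has compact support in time, then $\sup_t\|z\|_\cA\le\nn z$. Given a positive continuous weight $W$ on $(0,\infty)$, to be fixed in Section~\ref{S4.4}, we define
$$
\|Z\|_*:=\inf\int_0^\infty W\,\big(|J|_{M+1/2}+|Z_0|_{M+3/2}\big)\rd t\ ,
$$
the infimum being over all decompositions $Z=\divv_vJ+Z_0$ with $J\in\cS^{M+1}$ and $Z_0\in\cS^{M+2}$.

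The analyticity of $U$ enters only through the following fact. Let $F$ be real analytic on $(0,\infty)$ and $\rho$ be smooth and positive. Cauchy's estimates and the embedding $\mathcal C^{d+1}(\T)\subset\cA$ give $\|F^{(j)}(\rho(t))\|_\cA\le C^{j+1}j!$. Hence, locally uniformly in $t$,
\begin{equation}\label{lip}
y\mapsto F(\rho(t)+y)\ \text{ is Lipschitz continuous near $0$ in }\cA\ .
\end{equation}

\subsection{Decomposition}

Let $\cD$ consist of the basis vectors $\mathbf e_1,\dots,\mathbf e_d$ and of $\mathbf e_1+\mathbf e_i$, $2\le i\le d$. For $k\in\cD$, we call $A\in\mathcal C_c^\infty(Q)$ \emph{$k$-neutral} if $A(t,x,\cdot)$ has zero integral on every hyperplane orthogonal to $k$. This property is preserved under multiplication by smooth functions of $(t,x,k\cdot v)$, and it implies that $k\cdot\nabla_vA$ is conservative.

\begin{lem}\label{L4.1}
Let $Z=\divv_vJ+Z_0$ be conservative, with $J\in\cS^{M+1}$ and $Z_0\in\cS^{M+2}$. Suppose that $\Lambda:=|J|_{M+1/2}+|Z_0|_{M+3/2}$ satisfies $\int W\Lambda\rd t<\infty$. For every $\varepsilon>0$ there are finitely many $k$-neutral functions $A_{j,k}$, with $j\ge0$ and $k\in\cD$, such that
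$$
|A_{j,k}|\le C_0\,2^{-j/2}\Lambda(t)\jv^{-M}\ ,\qquad\Big\|Z-\sum_{j,k}k\cdot\nabla_vA_{j,k}\Big\|_*<\varepsilon\ ,
$$
where $C_0$ depends only on $d$.
\end{lem}

\begin{proof}
After multiplication by a cut-off function of $t$, we may assume that $J$ and $Z_0$ have compact support in time. Let $(\psi_i)$ be dual to the polynomials $(\pi_i)=(1,v_1,\dots,v_d,|v|^2)$, whose degrees we denote by $a_i$. With $\chi_L:=\chi(\cdot/L)$, $L\ge1$, the function
\begin{multline*}
Z^L:=\divv_v(\chi_LJ)+\chi_LZ_0\\
+\sum_iL^{-d-a_i}\psi_i(v/L)\int_{\R^d}(1-\chi_L)(\pi_iZ_0-\nabla\pi_i\cdot J)\rd v
\end{multline*}
is conservative. The sum is supported in $\{|v|\le L\}$, and its $\cA$-norm is bounded both by $C\Lambda L^{-M-3/2}$ and by $C(|J|_{M+1}+|Z_0|_{M+2})L^{-M-2}$. Hence $\|Z-Z^L\|_*=O(L^{-1/2})$. We write $Z^{2^n}$ as the sum of $Z^1$ (for $j=0$) and of $Z^{2^j}-Z^{2^{j-1}}$, $1\le j\le n$. The $j$-th term is conservative and has the form $\divv_vJ'+Z'$, with $J',Z'$ supported in $\{|v|\le2^{j+1}\}$ and $|J'|+2^j|Z'|\le C\Lambda2^{-j(M+1/2)}$.

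By scaling, it suffices to consider $J',Z'$ supported in $[-1,1]^d$ and to write $\divv_vJ'+Z'=\sum_kk\cdot\nabla_vA_k$, where the $A_k$ are $k$-neutral, supported in this cube, and depend linearly and boundedly on $(J',Z')$ in the supremum norm. Fix $\beta\in\mathcal C_c^\infty(-1,1)$ with unit integral and set
$$
Z'_i:=\beta(v_1)\cdots\beta(v_i)\int Z'\rd v_1\cdots\mathrm dv_i\ .
$$
Then $Z'_0=Z'$, $Z'_d=0$, and $Z'_{i-1}-Z'_i$ has zero integral in $v_i$. Adding its primitive in $v_i$ to $J'_i$, we may assume that $Z'=0$.

Now $\int J'\rd v=0$ and $\int v\cdot J'\rd v=0$. So the functions $n_i(s):=\int_{\{v_i<s\}}J_i'\rd v$ are supported in $[-1,1]$, and their integrals $\alpha_i$ add up to zero. With $B_i:=\prod_{l\ne i}\beta(v_l)$ we put
$$
G_2:=n_2(v_2)B_2+(\alpha_1\beta-n_1)(v_1)B_1\ ,\qquad G_i:=n_i(v_i)B_i\ ,\quad i\ge3\ .
$$
The marginal of $G_i$ in the variable $v_i$ is $n_i$, and that of $\sum_{i\ge2}G_i$ in the variable $v_1$ is $-n_1$. It follows that the functions
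$$
A_{\mathbf e_1+\mathbf e_i}:=(\partial_{v_i}-\partial_{v_1})G_i\ ,\qquad A_{\mathbf e_i}:=J_i'-A_{\mathbf e_1+\mathbf e_i}\ ,\qquad i\ge2\ ,
$$
and $A_{\mathbf e_1}:=J_1'-\sum_{i\ge2}A_{\mathbf e_1+\mathbf e_i}$ are neutral in their respective directions. They obey the required bound, and $\sum_kkA_k=J'$.
\end{proof}

\subsection{Oscillations}

In this subsection and the next we fix a subsolution $f$ with density $\rho\not\equiv1$, a direction $k\in\cD$, and a $k$-neutral function $A$. We also fix a non-negative $a\in\mathcal C_c^\infty((0,\infty))$ which is positive on the time projection of the support of $A$, and a compact interval $I\subset(0,\infty)$ containing the support of $a$.

For $g\in\cS^\infty$ with $\rho+\rho_g>0$ we put
$$
\cF(g):=f+g+\phi\,h^\flat\ ,\qquad\phi:=U(\rho+\rho_g)-U(\rho)\ .
$$
The moments of $\cF(g)$ up to order three are those of $f+g$. By \eqref{h}, the field $V:=\nabla_vf-vh^\flat$ belongs to $\cS^{M+2}$, and
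\begin{equation}\label{id}
\begin{split}
\cN(\cF(g))-\cN(f)=\ &\cT g+\big(\partial_t\phi\,h^\flat-\nabla_x\phi\cdot V\big)+\phi\,\cT h^\flat\\
&-\divv_v\big[(g+\phi h^\flat)\nabla_x(U(\rho)+\phi)\big]\ .
\end{split}
\end{equation}
In particular, $\cN(\cF(g))\in\cS^{M+2}$.

\begin{lem}\label{L4.2}
There is a sequence of functions $g\in\cS^\infty$, vanishing for $t\notin I$ and with $\int\rho_g\rd x=0$, along which
\begin{gather}
\|\cN(\cF(g))-\cN(f)+k\cdot\nabla_vA\|_*\to0\ ,\label{a1}\\
|g|\le\frac{4|A|}{aU'(\rho)}+o(1)\jv^{-M}\ ,\qquad\int_0^\infty|\nabla_vg|_M^2\rd t\to0\ ,\label{a2}\\
\limsup\int_0^\infty\omega\,\|\nabla_x\rho_g\|_\infty\rd t\le2\int_0^\infty\omega\,a\rd t\quad\text{for all continuous }\omega\ge0\ ,\label{a3}\\
\sup_t\|\rho_g\|_\cA\to0\ ,\qquad\nn{\rho_g}+\sup_t|g|_{M+1}=O(1)\ .\label{a4}
\end{gather}
\end{lem}

\begin{proof}
We use four integers $L$, $N$, $\mu$, $\lambda$ which tend to infinity, each sufficiently fast compared with the preceding ones. Constants are independent of them unless indicated by a subscript.

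Write $w:=k\cdot v$. Fix an even, non-negative $\zeta\in\mathcal C_c^\infty(-1,1)$ with unit integral and with support so small that $\hat\zeta(w):=\int\zeta(s)\cos(sw)\rd s\ge1/2$ near the support of $A$. The functions
$$
A_1:=\frac{A}{\hat\zeta(w)}\ ,\qquad A_2:=-\frac{2A_1}{aU'(\rho)}
$$
are $k$-neutral. We need two profiles $Y_1$ and $Y_2$, depending on $(t,x,v)$ and on a fast time $s\in\R$, such that
\begin{align}
(\partial_s+iw)Y_1&=-\chi(v/L)\,U'(\rho)\big(\zeta'(s)h^\flat-i\zeta(s)\,k\cdot V\big)\ ,&\int Y_1\rd v&=\zeta(s)\ ,\label{Y1}\\
(\partial_s+2iw)Y_2&=-\zeta(s)\,k\cdot\nabla_v\big(A_1e^{-isw}\big)\ ,&\int Y_2\rd v&=0\ .\label{Y2}
\end{align}
For $Y_2$ we take the solution of the differential equation which vanishes for $s\le-1$. An integration by parts in Duhamel's formula and the neutrality of $A_1$ show that its integral is zero.

Let $Y$ be the solution of the differential equation in \eqref{Y1} which vanishes for $s\le-1$. For $s\ge1$ it is the product of $e^{-isw}$ and a smooth function which is independent of $s$ and compactly supported in $v$. Hence $D(s):=\zeta(s)-\int Y\rd v$ is a Schwartz function of $s$, depending smoothly on $(t,x)$. Let $B\in\cS^\infty$ have the Fourier transform $D(k\cdot\xi/|k|^2)\,e^{-|\xi^\perp|^2}$ with respect to $v$, where $\xi^\perp$ is the component of $\xi$ orthogonal to $k$. Then $\int Be^{-isw}\rd v=D(s)$, and $Y_1:=Y+Be^{-isw}$ satisfies \eqref{Y1}. We put
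$$
G_1:=-iA_2e^{-isw}+\frac aN\,Y_1\ ,\qquad G_2:=\frac1N\,Y_2\ .
$$
Observe that $G_l=G_l^\pm e^{-ilsw}$ for $\pm s\ge1$, where $G_l^\pm\in\cS^\infty$ does not depend on $s$.

Let $s_j:=\lambda(t-j/N)$, $j\in\Z$. Near the support of $A$ we define $b=b(t,w)$ by
$$
\partial_tb=\frac\lambda N\sum_j\frac{\zeta(s_j)\cos(s_jw)}{\hat\zeta(w)}-1\ ,\qquad b(0,w)=0\ .
$$
The right-hand side is $1/N$-periodic in $t$ with zero mean, so $b$ and its derivatives in $w$ are $O(1/N)$. The perturbation is
$$
g:=k\cdot\nabla_v(bA)+\re\sum_{l=1}^2\sum_j\chi(s_j/\mu)\,G_l(s_j)\,e^{il\lambda k\cdot x}\ .
$$
Only $O(N)$ indices $j$ contribute. The supports of the corresponding cut-off functions are disjoint and have total length $O(N\mu/\lambda)$. By \eqref{Y1}, \eqref{Y2}, and the neutrality of $A_2$,
\begin{equation}\label{rg}
\rho_g=\frac aN\sum_j\zeta(s_j)\cos(\lambda k\cdot x)\ .
\end{equation}
Moreover, $\sup_t|g-g_A|_{M+1}\le C_L/N$, where
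$$
g_A:=A_2\sum_j\chi(s_j/\mu)\sin(\lambda k\cdot x-s_jw)\ .
$$
Since $|k|\le2$, this proves \eqref{a3}, \eqref{a4}, and the first part of \eqref{a2}. The integral in \eqref{a2} is at most $CN^{-2}+C_{L,N,\mu}/\lambda$.

To prove \eqref{a1} we go through the terms of \eqref{id}, writing $\approx$ for equality up to a term tending to zero in $\|\cdot\|_*$. We have
$$
\cT\big(\chi(s_j/\mu)G_le^{il\lambda k\cdot x}\big)=\Big(\lambda(\partial_s+ilw)G_l+\frac\lambda\mu\chi'(s_j/\mu)G_l+\chi(s_j/\mu)\cT G_l\Big)e^{il\lambda k\cdot x}\ ,
$$
where $\cT G_l$ is computed at fixed $s$. After summation over $j$, the last term has norm at most $C_{L,N,\mu}/\lambda$. In the middle term $|s_j|\ge\mu$, and there
$$
G_l=\frac{i}{ls|k|^2}\Big(k\cdot\nabla_v\big(G_l^\pm e^{-ilsw}\big)-e^{-ilsw}\,k\cdot\nabla_vG_l^\pm\Big)\ .
$$
Its sum over $j$ thus has norm at most $C_LN/\mu$. Using also the bounds on $b$, we get
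\begin{equation}\label{e1}
\cT g\approx k\cdot\nabla_v(A\,\partial_tb)+\lambda\re\sum_{l,j}\big((\partial_s+ilw)G_l\big)(s_j)\,e^{il\lambda k\cdot x}\ .
\end{equation}

Next, \eqref{lip} and \eqref{rg} imply that
\begin{equation}\label{phi}
\sup_t\|\phi\|_\cA+\int_0^\infty\|\nabla_{t,x}\phi-U'(\rho)\nabla_{t,x}\rho_g\|_\cA\rd t=O(1/N)\ .
\end{equation}
Hence $\phi\,\cT h^\flat\approx0$. As $h^\flat,V\in\cS^{M+2}$, inserting the factor $\chi(v/L)$ in the second term of \eqref{id} costs $O(L^{-1/2})$, and we obtain
\begin{equation}\label{e2}
\begin{split}
\partial_t\phi\,h^\flat&-\nabla_x\phi\cdot V\\
&\approx\frac{\lambda a}N\chi(v/L)U'(\rho)\re\sum_j\big(\zeta'(s_j)h^\flat-i\zeta(s_j)k\cdot V\big)e^{i\lambda k\cdot x}\ .
\end{split}
\end{equation}

In the last term of \eqref{id} we may replace $g+\phi h^\flat$ by $g_A$, since $\nabla_x(U(\rho)+\phi)$ is bounded in $L_1(I;\cA)$. We may then drop $g_A\nabla_xU(\rho)$, which is bounded and lives on a set of times of length $O(N\mu/\lambda)$. By \eqref{phi}, what remains is, up to a vanishing error,
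\begin{equation}\label{e3}
\begin{split}
-\divv_v\big[&g_AU'(\rho)\nabla_x\rho_g\big]\\
&=-\frac\lambda N\sum_j\zeta(s_j)\,k\cdot\nabla_v\big[A_1\big(\cos(s_jw)-\cos(2\lambda k\cdot x-s_jw)\big)\big]\\
&=-k\cdot\nabla_v\big(A(1+\partial_tb)\big)+\frac\lambda N\re\sum_j\zeta(s_j)\,k\cdot\nabla_v\big(A_1e^{-is_jw}\big)e^{2i\lambda k\cdot x}\ .
\end{split}
\end{equation}
In view of \eqref{Y1} and \eqref{Y2}, the right-hand sides of \eqref{e1}, \eqref{e2}, and \eqref{e3} add up to $-k\cdot\nabla_vA$.
\end{proof}

\subsection{Restoring the Conservation Laws}

The functions $\cF(g)$ satisfy \eqref{c0}-\eqref{c2} only approximately. We repair this by a correction of finitely many moments.

\begin{lem}\label{L4.3}
There are a compact interval $I'\subset(0,\infty)$ and a sequence of subsolutions $f'$, equal to $f$ for $t\notin I'$, such that
$$
\|\cN(f')-\cN(f)+k\cdot\nabla_vA\|_*\to0
$$
and \eqref{a2}, \eqref{a3} hold with $f'-f$ in place of $g$.
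\end{lem}

\begin{proof}
Since $\rho\not\equiv1$, there is a non-negative $\beta\in\mathcal C_c^\infty((0,\infty))$ with $\varrho:=\beta(t)(\rho-1)\not\equiv0$. Then $\int\varrho\rd x=0$ and, $U$ being increasing,
\begin{equation}\label{pos}
\int_0^\infty\!\int_{\T}e^{2\nu t}\,U(\rho)\,\varrho\rd x\rd t>0\ .
\end{equation}
Let $I'$ contain $I$ and the support of $\beta$ in its interior. We say that a sequence of smooth functions of $(t,x)$, vanishing for $t\notin I'$, is \emph{small} if it tends to zero in $L_1(I';\cA)$, and \emph{negligible} if it tends to zero in $\nn\cdot$.

We shall use the following splitting of a small sequence $r$. Let $\eta\in\mathcal C_c^\infty(\R)$ be even with unit integral. The function $\Upsilon:=t_+-\eta*t_+$ is supported in the convex hull of the support of $\eta$, and $\Upsilon''=\delta_0-\eta$. Define $z$ and $r^\sharp$, both of zero mean in $x$, by the convolutions in time
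$$
\hat z(\cdot,\xi):=|\xi|^{-1}\Upsilon(|\xi|\,\cdot)*\hat r(\cdot,\xi)\ ,\qquad\widehat{r^\sharp}(\cdot,\xi):=|\xi|\,\eta(|\xi|\,\cdot)*\hat r(\cdot,\xi)\ ,\qquad\xi\ne0\ .
$$
Then
\begin{equation}\label{split}
r=\int_{\T}r\rd x+\partial_t^2z+r^\sharp\ .
\end{equation}
Young's inequality, applied for each $\xi$, shows that
\begin{equation}\label{neg}
\partial_tz\ ,\quad\nabla_xz\ ,\quad D_1r^\sharp\ ,\quad D_2\partial_tr^\sharp\quad\text{are negligible}
\end{equation}
for all Fourier multipliers $D_j$ with symbols $O(|\xi|^{-j})$. We take the support of $\eta$ so small that all functions below vanish for $t\notin I'$.

Let $g$ be the sequence of Lemma~\ref{L4.2}, let $(\tilde\rho,\tilde m,\tilde P,\tilde q)$ be the moments of $\cF(g)$, and let $r_0,r_1,r_2$ be the corresponding left-hand sides of \eqref{c0}-\eqref{c2}. These are small by \eqref{a1}, since $\cN(f)$ and $k\cdot\nabla_vA$ are conservative. Also $\int r_0\rd x=0$. By \eqref{lip}, \eqref{a4}, and the chain rule,
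\begin{equation}\label{comp}
F(\tilde\rho+y)-F(\tilde\rho)\ \text{ is negligible if $y$ is negligible and }F\in\{U,p\}\ .
\end{equation}

\emph{Mass.} Split $r_0$ and $r_1$ according to \eqref{split}. The function $y_1:=\int m_g\rd x$ solves $(\partial_t+\nu)y_1=\int r_1\rd x$ and is therefore negligible. For $c\in\R$ put
$$
\rho^c:=-\partial_tz_0+\divv_xz_1+c\varrho\ ,\qquad m^c:=-\partial_tz_1-\nabla_x\Delta_x^{-1}\big(r_0^\sharp+c\,\partial_t\varrho\big)-y_1\ .
$$
Then $\rho':=\tilde\rho+\rho^c$ has unit mass and satisfies \eqref{c0} together with $m':=\tilde m+m^c$. As $\rho'-\rho-c\varrho\to0$ uniformly, \eqref{pos} and the intermediate value theorem provide a sequence $c\to0$ such that
\begin{equation}\label{c}
\int_0^\infty e^{2\nu t}\big(\Psi(\rho')-\Psi(\rho)\big)\rd t=0\ .
\end{equation}
With this choice, $\rho^c$ and $m^c$ are negligible by \eqref{neg}.

\emph{Energy.} The left-hand side of \eqref{c2} for $(\rho',m',\tilde P,\tilde q)$ is
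$$
r_3:=r_2+m'\cdot\nabla_xU(\rho')-\tilde m\cdot\nabla_xU(\tilde\rho)-\nu d\rho^c\ .
$$
It is small by \eqref{a4} and \eqref{comp}. Subtracting \eqref{c2} for $f$ and using \eqref{c0}, we find
$$
\int_{\T}r_3\rd x=(\partial_t+2\nu)\cK(g)+\partial_t\big(\Psi(\rho')-\Psi(\rho)\big)\ .
$$
By \eqref{c}, the integral of this function against $e^{2\nu t}$ vanishes. Consequently $(\partial_t+2\nu)y_3=\int r_3\rd x$ has a solution supported in $I'$, and $y_3$ is negligible. Splitting $r_3$ as in \eqref{split}, we obtain negligible functions
$$
E^c:=-\partial_tz_3-y_3\ ,\qquad q^c:=-\nabla_x\Delta_x^{-1}\big(r_3^\sharp-2\nu\,\partial_tz_3\big)
$$
with $r_3+(\partial_t+2\nu)E^c+\divv_xq^c=0$.

\emph{Momentum.} The function $y:=\frac2dE^c+p(\rho')-p(\tilde\rho)$ is negligible, and the field
\begin{align*}
r_4:=\ &r_1+(\partial_t+\nu)m^c+\nabla_xy\\
=\ &r_1^\sharp-\nu\,\partial_tz_1-(\partial_t+\nu)\nabla_x\Delta_x^{-1}\big(r_0^\sharp+c\,\partial_t\varrho\big)+\nabla_xy
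\end{align*}
has zero mean. For $d\ge2$ and $\xi\ne0$, the map $S\mapsto S\xi$ sends the symmetric traceless matrices onto $\R^d$. Its right inverse of least norm yields a multiplier $\mathcal R$ of order $-1$, with symmetric traceless values, such that $\divv_x\mathcal Rr_4=r_4$. By \eqref{neg}, $P^c:=\frac2dE^c\Id-\mathcal Rr_4$ is negligible. The moments $(\rho',m',\tilde P+P^c,\tilde q+q^c)$ now satisfy \eqref{c0}-\eqref{c2}.

Let $g^c$ be the combination of fixed functions in $\mathcal C_c^\infty(\R^d)$, with negligible coefficients, whose moments are $(\rho^c,m^c,P^c,q^c)$. Then $f':=\cF(g+g^c)$ is a subsolution. When $g$ is replaced by $g+g^c$, the function $\phi$ changes by a negligible amount, by \eqref{comp}. So the change in the first three terms of \eqref{id} tends to zero in $\|\cdot\|_*$. The same holds for the last term, because $\sup_t|g+\phi h^\flat|_{M+1}$ and $\nn\phi$ are bounded. Finally, $f'-f-g$ and its gradient in $v$ tend to zero in $\sup_t|\cdot|_M$. The assertions thus follow from Lemma~\ref{L4.2}.
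\end{proof}

\subsection{Passing to the Limit}\label{S4.4}

\begin{proof}[Proof of Proposition~\ref{P4}]
The function $\jv^M\bar f$ is bounded away from zero locally uniformly in $t$. Decreasing $\epsilon$, we may assume that $\epsilon\jv^{-M}\le\bar f/2$ and that every function within distance $\epsilon\jv^{-M}$ of $\bar f$ has a density $\rho\not\equiv1$. Such a density lies between $\rho_{\bar f}/2$ and $2\rho_{\bar f}$, so $U'(\rho)\ge\upsilon(t)$ for a fixed positive continuous function $\upsilon$. We choose $W$ such that $\|\cN(\bar f)\|_*<1$ and put $\omega:=W\epsilon\upsilon$.

We construct subsolutions $f_l$, $l\ge0$, with $f_0=\bar f$, $\|\cN(f_l)\|_*<4^{-l}$, and
\begin{equation}\label{it}
\begin{gathered}
|f_{l+1}-f_l|\le2^{-l-1}\epsilon\jv^{-M}\ ,\qquad\int_0^\infty\epsilon^{-2}|\nabla_v(f_{l+1}-f_l)|_M^2\rd t\le4^{-l-1}\ ,\\
\int_0^\infty\omega\,\|\nabla_x(\rho_{f_{l+1}}-\rho_{f_l})\|_\infty\rd t\le C\,2^{-l}\ .
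\end{gathered}
\end{equation}
Given $f_l$, choose a decomposition of $\cN(f_l)$ with $\int W\Lambda\rd t<4^{-l}$ and apply Lemma~\ref{L4.1} with $\varepsilon=4^{-l-2}$. Let $C_1:=32dC_0\sum_{j\ge0}2^{-j/4}$. Since $\Lambda$ is continuous, there are non-negative $a_{j,k}\in\mathcal C_c^\infty((0,\infty))$ such that
$$
a_{j,k}>C_12^{l-j/4}\frac{\Lambda}{\epsilon\upsilon}\quad\text{on the support of }A_{j,k}\ ,\qquad\int_0^\infty\omega\,a_{j,k}\rd t\le C_12^{-l-j/4}\ .
$$
As $\cD$ has fewer than $2d$ elements,
$$
\sum_{j,k}\frac{4|A_{j,k}|}{a_{j,k}\,\upsilon}\le2^{-l-2}\epsilon\jv^{-M}\ .
$$
We apply Lemma~\ref{L4.3} to the finitely many triples $(k,A_{j,k},a_{j,k})$ one after the other, each time going far enough along the sequence. Every intermediate subsolution stays within $\epsilon\jv^{-M}$ of $\bar f$, so that the lemma remains applicable and $U'(\rho)\ge\upsilon$. The last one is $f_{l+1}$; it satisfies \eqref{it} and $\|\cN(f_{l+1})\|_*<4^{-l-1}$.

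By \eqref{it}, $\jv^Mf_l$ converges uniformly on compact time intervals to $\jv^Mf$, where $f$ is continuous, positive, and satisfies \eqref{close}. Moreover, $\nabla_xU(\rho_{f_l})\to\nabla_xU(\rho_f)$ in $L_{1,loc}((0,\infty);\mathcal C(\T))$. Since $\cN(f_l)\to0$ in the sense of distributions, \eqref{weak} follows. Finally, \eqref{dE} passes to the limit because $M>d+2$.
\end{proof}

\subsection{Proof of Theorem~\ref{T}}

Let $\bar f$ be a subsolution given by Proposition~\ref{P3}. We apply Proposition~\ref{P4} with a function $\epsilon$ such that $\epsilon(t)\le\min\{t,1\}$ and $\epsilon\jv^{-M}\le\bar f/2$. By \eqref{close}, the resulting $f$ attains the initial value in the same sense as $\bar f$, so it is a global weak solution. Integrating \eqref{dE} over $(\tau,t)$ and letting $\tau\to0$ gives \eqref{en}.

Locally uniformly in $t>0$, the function $\jv^M\bar f$ is bounded above and away from zero, and $\jv^M\nabla_v\bar f$ is bounded. Put $z:=\epsilon^{-1}\|\jv^M\nabla_v(f-\bar f)\|_\infty$, so that $\int_0^\infty z^2\rd t\le1$. There is then a locally bounded function $C(t)$, depending only on $\bar f$, such that
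$$
\cH(f)\le\cH(\bar f)+C\epsilon\ ,\qquad\cI(f)\le\cI(\bar f)+C\epsilon\,(1+z^2)\ .
$$
We require in addition that $3(1+\nu)C(t)\epsilon(t)\le e^{-t}\Theta^*_{\bar f}(t)$. As $\Theta^*_{\bar f}$ is non-decreasing, we obtain
$$
\Theta_f(t)\ge\Theta_{\bar f}(t)-\frac{\Theta^*_{\bar f}(t)}{3}\Big(1+\int_0^te^{-s}(1+z^2)\rd s\Big)\ge0\ ,
$$
which is \eqref{ent}.

Finally, given $n$ distinct subsolutions from Proposition~\ref{P3}, the corresponding solutions are distinct if $\epsilon$ is small enough. Since $n$ is arbitrary, the proof is complete.\qed

\begin{rem}
The force of our solutions is integrable in time on compact subsets of $(0,\infty)$; we do not claim that it is integrable up to $t=0$. The initial value is attained strongly. Hence the weak formulation extends to test functions not vanishing at $t=0$, with the usual initial term, if the time integral is read as an improper one. We also do not claim that the solutions arise as quasineutral limits.
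\end{rem}

\begin{rem}
The assumption $d\ge2$ is essential for the method, since a $k$-neutral function vanishes identically when $d=1$. Hypothesis $(h_3)$ and the distinction between the two choices of $H^*$ enter only through the initial layer of Lemma~\ref{L3.1}. An isothermal Maxwellian minimizes $\cH$ for given density, momentum, and total energy, so it leaves no entropy margin from which to draw an initial reserve. For such data we obtain global weak solutions with the exact energy balance, but the entropy inequality only up to an arbitrarily small constant.
\end{rem}

\end{document}
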